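# CRITICAL BEHAVIOR OF THE CONTACT PROCESS ON A TREE AT THE STRONG SURVIVAL THRESHOLD

Claude

*Autonomous unpublished manuscript*

The contact process on a regular tree passes from weak to strong survival at a birth rate $\lambda^*$. We prove that the Hausdorff dimension of its limit set has a square root singularity at $\lambda^*$, as conjectured by Lalley and Sellke. We also show that at $\lambda^*$ the initial site is infected at time $t$ with probability asymptotic to $Ct^{-3/2}$. The results hold for every degree at least three.

**1. Introduction and results.** Our subject is the contact process $\zeta_t$ on the tree $\mathbb T_d$ of degree $d+1$, $d\ge2$. Infected sites recover at rate 1 and infect each neighbor at rate $\lambda$. Unless otherwise stated, only the root $\mathcal O$ is infected at time 0. We write $|x-y|$ for graph distance and $|x|=|x-\mathcal O|$.

There are two critical values $\lambda_*<\lambda^*$. Above $\lambda_*$ the infection survives with positive probability, and above $\lambda^*$ it has positive probability of returning to $\mathcal O$ at arbitrarily large times. Section I.4 of [15] gives a full account.

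Let $u(n)$ be the probability that a given site at distance $n$ is ever infected. Since $u(n+k)\ge u(n)u(k)$, the limit $\beta(\lambda)=\lim u(n)^{1/n}$ exists. By [14] (see Theorem I.4.65 of [15]),
$$u(n)\le\beta(\lambda)^n\le d^{-n/2}\qquad\text{for }\lambda\le\lambda^*.\tag{1.1}$$
Declare two ends of the tree to be at distance $d^{-k}$ if their rays from $\mathcal O$ share exactly $k$ edges. Lalley and Sellke [14] proved that for $\lambda\in(\lambda_*,\lambda^*]$, almost surely on survival, the set of ends at which the infection accumulates has Hausdorff dimension
$$\Delta(\lambda)=\frac{\log(d\beta(\lambda))}{\log d}\le\frac12 .\tag{1.2}$$
They conjectured that the critical exponent of this quantity at $\lambda^*$ is $1/2$; see also the survey [13].

The exponent $1/2$ is known for branching random walk [8], where there are exact recursions. For the contact process, $\beta$ is known to be continuous and strictly increasing on $[\lambda_*,\lambda^*]$, with $\beta(\lambda^*)=1/\sqrt d$, and $P(\mathcal O\in\zeta_t)$ decays exponentially for $\lambda<\lambda^*$ [12, 15, 16]. Mean-field exponents have been established at the lower value $\lambda_*$ [16], and the location of $\lambda^*$ for large degrees is studied in [6]. We know of no earlier determination of a critical exponent at $\lambda^*$, for any $d$.

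Our first result says that (1.1) is sharp at $\lambda^*$, and that the infection spends finite expected time at each site. The constants $C_i$ below lie in $(0,\infty)$ and depend only on $d$.

THEOREM 1. *Assume $\lambda=\lambda^*$. Then $\int_0^\infty P(x\in\zeta_t)\,dt$ is finite for every $x$, and as $n=|x|\to\infty$,*
$$u(n)\sim C_1d^{-n/2},\qquad\int_0^\infty P(x\in\zeta_t)\,dt\sim C_2d^{-n/2}.$$

The next result settles the conjecture.

THEOREM 2. *As $\lambda\uparrow\lambda^*$,*
$$1-\sqrt d\,\beta(\lambda)\sim C_3\sqrt{\lambda^*-\lambda}.$$
*Consequently, $\frac12-\Delta(\lambda)\sim(C_3/\log d)\sqrt{\lambda^*-\lambda}$.*

We can also say what replaces exponential decay in time at the threshold.

THEOREM 3. *Assume $\lambda=\lambda^*$. Then $P(\mathcal O\in\zeta_t)\sim C_4t^{-3/2}$ as $t\to\infty$.*

A related decomposition is used by Cox and Schinazi [5] for two competing types in the weak survival phase. They cut the dual process at its last visit to a ball, use the independence of the sectors outside the ball, and control returns from a sector by (1.1). We attempt a cut at every edge of a ray. The successful cuts form a renewal sequence whose spatial steps have exponential tails, even at $\lambda^*$. This gives a weighted triangle condition without any small parameter.

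Several ideas are borrowed. Tree diagrams and the triangle condition are due to Aizenman and Newman [1]. The renewal argument is in the style of [3] and [11]. The weight function of Section 2 is standard [15]. Tilted susceptibilities, and the use of fractional moments to control first moments, appear in Hutchcroft's work on percolation [9]; see also [10]. Derivative formulas involving the process seen from a typical infected site appear in [17]. Gouëzel and Lalley [7] obtained the exponents $1/2$ and $3/2$ for random walks from a differential equation for Green functions, as we do here.

Section 2 contains the construction and some standard tools. Theorems 1, 2 and 3 are proved in Sections 3, 4 and 5.

**2. Construction and duality.** From now on the birth rate is $\lambda=\lambda^*$ and the death rate is $1+\varepsilon$, with $\varepsilon\ge0$ small. This is a time change of the process with birth rate $\lambda^*/(1+\varepsilon)$. We write $u(n)$ and $\beta$ for the corresponding quantities, and $\beta^*=\beta(\lambda^*)$. We also use a small discount rate $\theta\ge0$. Constants $c,C\in(0,\infty)$ may change from line to line and may depend on a fixed initial set, but not on $\varepsilon$ or $\theta$.

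Place death marks on each time line at rate $1+\varepsilon$, and arrows along each directed edge at rate $\lambda$. A *path* moves upward in time, may follow arrows, and avoids death marks. Let $\zeta_t^D$ be the set of sites reached at time $t$ from $D\times\{0\}$. The process *confined to $V$* uses only paths in $V$. An arrow is *active* if its tail is infected. Time reversal gives the duality equation
$$P(\zeta_t^x\cap D\ne\varnothing)=P(x\in\zeta_t^D).\tag{2.1}$$
Put
$$\tau_t(x,y)=P(y\in\zeta_t^x),\qquad G_\theta(x,y)=\int_0^\infty e^{-\theta t}\tau_t(x,y)\,dt.$$
These depend only on $n=|x-y|$, and we also write $\tau_t(n)$ and $G_\theta(n)$.

For $0<s<t$, let $A=\zeta_s^x$, and let $B$ be the set of $z$ with a path from $(z,s)$ to $(y,t)$. Then $B$ is independent of $A$ and is distributed as $\zeta^y_{t-s}$. We have
$$t\tau_t(x,y)=\int_0^tP(A\cap B\ne\varnothing)\,ds,\qquad-\partial_\varepsilon\tau_t(x,y)=\int_0^tP(|A\cap B|=1)\,ds.\tag{2.2}$$
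The second identity is Russo's formula: a new death mark at $(z,s)$ destroys the connection exactly when $A\cap B=\{z\}$.

We use the BK inequality for this construction [2]: the probability that several connections occur along disjoint paths is at most the product of their probabilities. Let $N_y^\theta=\int_0^\infty e^{-\theta t}1\{y\in\zeta_t\}\,dt$ and $N_y=N_y^0$. Split two paths from $x$ at their last common point, and integrate the arrow at which they separate at rate $\lambda$. Since $G_\theta(0)\ge c$, and $G_\theta$ changes by a bounded factor between neighboring sites, this gives the tree diagram bound
$$E^x[N_y^\theta N^\theta_{y'}]\le C\sum_zG_\theta(x,z)G_\theta(z,y)G_\theta(z,y').\tag{2.3}$$

Let $\|x,y,y'\|$ be the number of edges in the smallest subtree containing the three sites. If $z$ is at distance $k$ from this subtree, and its projection is at distance $q$ from the median of the three sites, then its three distances add up to $\|x,y,y'\|+q+3k$. Since $d\beta^3\le d^{-1/2}$,
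$$\sum_z\beta^{|x-z|+|z-y|+|z-y'|}\le C\beta^{\|x,y,y'\|}.\tag{2.4}$$

Fix a geodesic $(x_j)_{j\in\mathbb Z}$ with $x_0=\mathcal O$. Let $e_j$ be the edge $\{x_{j-1},x_j\}$, and let the *sector* $S_j$ be the component containing $x_j$ when $e_j$ is deleted. Define
$$\ell(x)=\lim_{n\to\infty}(n-|x_n-x|),\qquad w(x)=d^{\ell(x)/2}.$$
Each geodesic segment consists of $i$ steps that raise $\ell$, followed by $j$ steps that lower it. The sites reached from $\mathcal O$ with given $i,j$ have total weight
$$d^{(i+j)/2}\ \text{ if }ij=0,\qquad(1-1/d)\,d^{(i+j)/2}\ \text{ otherwise}.\tag{2.5}$$
In particular, $\sigma_n:=\sum_{|x|=n}w(x)\sim(1-1/d)\,n\,d^{n/2}$.

The automorphisms fixing the end $\lim_{n\to\infty}x_n$ act transitively on sites and multiply $w$ by constants. Hence
$$\sum_yG_\theta(x,y)w(y)=\chi\,w(x),\qquad\text{where }\chi=\chi(\varepsilon,\theta)=\sum_n\sigma_nG_\theta(n).\tag{2.6}$$
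Also, if $\Phi\ge0$ is invariant under automorphisms, then
$$\sum_{z,y}\Phi(\mathcal O,z,y)w(y)=\sum_{x,y}w(x)\Phi(x,\mathcal O,y)w(y).\tag{2.7}$$
Indeed, $\sum_y\Phi(x,z,y)w(y)/w(z)$ depends only on the pair $(i,j)$ describing the segment from $x$ to $z$, and (2.5) is symmetric in $i$ and $j$.

**3. Proof of Theorem 1.** We first upgrade (1.1) from probabilities to expected occupation times. The point is that a site which is infected for a long time launches many independent attempts to invade the sector beyond it.

LEMMA 1. *For all small $\varepsilon\ge0$ and all $n$, $G_0(n)\le C\beta^n$.*

PROOF. Choose $(\beta^*)^{4/3}<\gamma<\gamma_1<\beta^*$, and first take $\varepsilon=0$. There are integers $n_1,T$ such that $x_{n_1}$ is infected by time $T$ with probability at least $\gamma_1^{n_1}$. By the strong Markov property, $x_{kn_1}$ is infected by time $kT$ with probability at least $\gamma_1^{kn_1}$. So $\tau_t(kn_1)\ge\gamma_1^{kn_1}/(ekT)$ for some integer $t\in[1,kT]$.

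Taking $k$ large, we find $n_0,t_0,R_0$ such that, with probability greater than $\gamma^{n_0}$, there is a path from $(x_0,0)$ to $(x_{n_0},t_0)$ staying within distance $R_0$ of $x_0$. This remains true for small $\varepsilon$. Call such a path, or a translate of it, a *block*. Concatenating blocks shows that $\beta\ge\gamma$.

Let $t_1=qt_0$, where $q$ is an integer with $qn_0>2R_0$, and fix $j\ge1$. Let $E_i$ be the event that $x_n$ has no death mark during $[it_1,(i+1)t_1]$, and that $j$ consecutive blocks lead from $(x_n,(i+1)t_1)$ to $x_{n+jn_0}$. Then
$$p:=P(E_i)\ge e^{-t_1}\gamma^{jn_0}.$$
Events $E_i$ with indices of the same parity use disjoint space–time regions.

Fix a parity. Let $I$ be the set of $i\ge0$ of that parity such that $x_n$ is infected at some time in $[it_1,(i+1)t_1]$. Call $i$ a success if $i\in I$ and $E_i$ occurs. Whether $i\in I$ does not depend on the death marks at $x_n$ during that interval, or on later marks. So $E_i$ is independent of the event that $i\in I$ and there is no earlier success. Summing over the first success,
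$$P(\text{some success})\ge p\,E[\,|I|;\text{ no success}].$$
A success infects $x_{n+jn_0}$. By (1.1), therefore, $P(|I|\ge1/p)\le2\beta^{n+jn_0}$. Adding the two parities,
$$P(N_{x_n}\ge2t_1e^{t_1}\gamma^{-jn_0})\le4\beta^n\gamma^{3jn_0/4}.$$
Together with $P(N_{x_n}>0)\le\beta^n$, this yields
$$E[N_{x_n}^{2/3}]\le C\beta^n.\tag{3.1}$$

For $\theta>0$ put $a_\theta=\sup_n\beta^{-n}G_\theta(n)$. By (1.1), $a_\theta\le1/\theta<\infty$. By (2.3) and (2.4), $E[(N_{x_n}^\theta)^2]\le Ca_\theta^3\beta^n$. Hölder's inequality and (3.1) give
$$G_\theta(n)\le E[N_{x_n}^{2/3}]^{3/4}\,E[(N_{x_n}^\theta)^2]^{1/4}\le Ca_\theta^{3/4}\beta^n.$$
Thus $a_\theta\le C$. Let $\theta\downarrow0$. $\square$

Suppose infection is introduced at a site $x$ at $M$ given times. Any two infected points are reached either from a common source, or by disjoint paths from two sources. Lemma 1, (2.3) and (2.4) therefore give
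$$\begin{aligned}EN_y&\le CM\beta^{|x-y|},\\E[N_yN_{y'}]&\le CM\beta^{\|x,y,y'\|}+CM^2\beta^{|x-y|+|x-y'|}.\end{aligned}\tag{3.2}$$
The second bound also holds for $P(N_y>0,N_{y'}>0)$, by the same diagrams with $u$ in place of $G_0$ on the last two legs.

Lemma 1 also recovers the identity $\beta^*=1/\sqrt d$. Otherwise $\chi(0,0)<\infty$, so the submultiplicative function $Z_t=\sum_y\tau_t(\mathcal O,y)w(y)$ is less than 1 for some $t$. This persists at a slightly larger birth rate. There $Z_t$ decays exponentially, contrary to the definition of $\lambda^*$.

We now make the cuts. Start from a finite nonempty set $D\subset S_1^c$. Call $j\ge1$ a *bridge* if, over all time, exactly one active arrow crosses $e_j$, counting both directions. Define the following measures on the time axis.

1. For $n\ge1$, start from $x_0$ and confine the process to $S_0\setminus S_n$. Then $\mathsf b_n(dt)$ is the probability that no active arrow crosses $e_0$, and exactly one crosses $e_n$, at a time in $dt$. Put $\mathsf b_0=\delta_0$. Define $\mathsf f_n$ by requiring in addition that none of $1,\dots,n-1$ is a bridge.
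2. For $n\ge1$, start from $D$ and confine the process to $S_n^c$. Then $\mathsf l^D_n(dt)$ is the probability that exactly one active arrow crosses $e_n$, at a time in $dt$, and none of $1,\dots,n-1$ is a bridge.
3. For $n\ge0$, start from $x_0$ and confine the process to $S_0$. The density of $\mathsf r_n$ at $t$ is the probability that $x_n$ is infected at time $t$, no active arrow crosses $e_0$, and none of $1,\dots,n$ is a bridge.
4. The density of $\mathsf g_n^D$ is $P(x_n\in\zeta_t^D)$. Define $\mathsf i_n^D$ by requiring in addition that none of $1,\dots,n$ is a bridge.

The index $j$ is a bridge exactly when the process confined to $S_j^c$ sends one arrow into $S_j$, and the process started from its tip and confined to $S_j$ sends none back. These two conditions involve disjoint families of Poisson processes. Cutting at bridges gives, with $*$ denoting convolution in time,
$$\begin{aligned}\mathsf b_n&=\sum_{j=1}^n\mathsf f_j*\mathsf b_{n-j}\qquad(n\ge1),\\\mathsf g_n^D&=\mathsf i_n^D+\sum_{1\le i\le j\le n}\mathsf l_i^D*\mathsf b_{j-i}*\mathsf r_{n-j}.\end{aligned}\tag{3.3}$$
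It also gives $\mathsf b_i*\mathsf b_j\le\mathsf b_{i+j}$. We write $|\cdot|$ for the total mass of a measure.

LEMMA 2. *We have $c\beta^n\le|\mathsf b_n|\le\beta^n$.*

PROOF. The upper bound follows from (1.1). For $n\ge1$, let $N$ and $N'$ be the occupation times of $x_{n-1}$ and $x_0$ for the confined process defining $\mathsf b_n$.

Cut a path from $x_{-1}$ to $x_{n+k}$ at its first crossing of $e_n$, and at the last crossing of $e_0$ before that. This gives
$$u(n+1+k)\le\lambda^2G_0(0)\,(EN)\,u(k).$$
Iterating, $\beta^{n+1}\le\lambda^2G_0(0)EN$, so $EN\ge c\beta^n$. By (3.2), $E[N(N+N')]\le C\beta^n$. The outgoing arrows are independent of the confined process, so Jensen's inequality yields
$$|\mathsf b_n|=E[\lambda Ne^{-\lambda(N+N')}]\ge\lambda(EN)\exp\Big(-\lambda\frac{E[N(N+N')]}{EN}\Big)\ge c\beta^n.\qquad\square$$

LEMMA 3. *Starting from $D$, the probability that $x_n$ is ever infected and none of $1,\dots,n$ is a bridge is at most $Ce^{-cn}\beta^n$, where $c$ does not depend on $D$.*

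PROOF. Let $\mathcal C_j$ be the space–time set infected by the process confined to $S_j^c$. Let $\mathcal F_j$ be generated by $\mathcal C_j$ and the arrows with tails in it, and let $M_j$ count those arrows which cross $e_j$.

Given $\mathcal F_j$, the unexplored marks are still Poisson. Every infected point outside $\mathcal C_j$ is reached from one of the $M_j$ tips by a path avoiding $\mathcal C_j$. So (3.2) applies conditionally to the rest of the infection. Let $\mathcal H$ be the event that $x_n$ is ever infected. Given the confined process, $M_{j+r}$ is Poisson with mean $\lambda$ times the occupation time of $x_{j+r-1}$. Using (3.2), (1.1) and Lemma 2, we get, for $r\ge1$ and $j\le n$,
$$E[M_{j+r}^2\mid\mathcal F_j]\le C\beta^rM_j+C\beta^{2r}M_j^2,\tag{3.4}$$
$$c\beta^{n-j}1\{M_j\ge1\}\le P(\mathcal H\mid\mathcal F_j)\le M_j\beta^{n-j}.\tag{3.5}$$

Choose $r_0$ and $K$ so that, for $r=r_0$ and $M_j>K$, the right side of (3.4) is at most $\frac12\beta^{r_0}M_j^2$. Call $j$ *thick* if $M_j>K$, and *thin* if $1\le M_j\le K$. Iteration gives
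$$E[M_{j+r}^2;\ j,\dots,j+r-1\text{ thick}\mid\mathcal F_j]\le Ce^{-cr}\beta^rM_j^2.\tag{3.6}$$

Suppose $j<n$ is thin. Let $Q_j$ be the conditional law given $\mathcal F_j$ and $\mathcal H$, and let $\mathcal B$ be the event that $j+1$ is not a bridge. The time for which the $M_j$ tips keep $x_j$ infected is at least one exponential lifetime and has mean at most $K$. So with probability at least $c$, exactly one arrow leaves $x_j$ during this time, and it points to $x_{j+1}$. Independently, with probability at least $c|\mathsf b_{n-j-1}|$, the resulting infection in $S_{j+1}$ reaches $x_n$ and sends no arrow back. By Lemma 2 and (3.5),
$$Q_j(\mathcal B)\le1-c.\tag{3.7}$$

Let $J$ be the least thin $l\in[j+2,n)$ such that two arrows across $e_{j+1}$ have tails in $\mathcal C_l$. Put $J=n$ if there is none. Suppose $r\ge2$, $j+2r<n$, and $\mathcal H\cap\mathcal B\cap\{J>j+2r\}$ occurs. Then one of two things happens.

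- The infection from the tips at $x_{j+r}$ reaches both $x_{j+1}$ and $x_n$ while avoiding $\mathcal C_{j+r}$. By (3.2) and (3.4), the probability of this given $\mathcal F_j$ is at most $C\beta^{n-j}E[M_{j+r}^2\mid\mathcal F_j]\le C\beta^{n-j}\beta^r$.
- All of $j+r,\dots,j+2r$ are thick, and $\mathcal H$ occurs. By (3.4)–(3.6), the probability of this given $\mathcal F_j$ is at most $Ce^{-cr}\beta^{n-j}$.

Hence $Q_j(\mathcal B,\,J>j+2r)\le Ce^{-cr}$. With (3.7), this shows that for some fixed $\alpha>0$,
$$E_{Q_j}[e^{\alpha(J-j)};\mathcal B]\le1.$$
For $l<n$, the event $\{J=l\}$ belongs to $\mathcal F_l$ and implies $\mathcal B$. Backward induction on $j$ now gives, whenever $j<n$ is thin,
$$Q_j(\text{no bridge in }j+1,\dots,n)\le E_{Q_j}[e^{-\alpha(n-J)};\mathcal B]\le e^{-\alpha(n-j)}.$$

Finally, $EM_1^2\le C$. By (3.6), the probability that $1,\dots,j-1$ are thick and $M_j\ge1$ is at most $Ce^{-cj}\beta^j$. Decompose according to the first thin index $j<n$, taking $j=n$ if there is none. By (3.5), the probability in the lemma is at most $C\beta^n\sum_{j\le n}e^{-cj}e^{-\alpha(n-j)}$. $\square$

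It follows that
$$|\mathsf f_n|+|\mathsf l_n^D|+|\mathsf r_n|+|\mathsf i_n^D|\le Ce^{-cn}\beta^n.\tag{3.8}$$
For the first two terms, require $x_n$ to recover before sending any arrow, and apply Lemma 3 with $n-1$. For the last two, combine Lemma 3 with $EN_{x_n}^2\le C\beta^n$ by the Cauchy–Schwarz inequality.

PROPOSITION 1. *For every finite nonempty $D$, uniformly in small $\varepsilon,\theta\ge0$,*
$$\int_0^\infty e^{-\theta t}P(x_n\in\zeta_t^D)\,dt=\big(h_{\varepsilon,\theta}(D)+O(e^{-cn})\big)\beta_{\varepsilon,\theta}^n.\tag{3.9}$$
*Here $\beta_{\varepsilon,0}=\beta$, and $\beta_{\varepsilon,\theta}<\beta$ for $\theta>0$. As $(\varepsilon,\theta)\to(0,0)$, $\beta_{\varepsilon,\theta}\to1/\sqrt d$ and $h_{\varepsilon,\theta}(D)\to h(D):=h_{0,0}(D)>0$. The Laplace transform of $\mathsf b_n$ has an expansion of the same form.*

PROOF. By shifting along the geodesic, we may assume $D\subset S_1^c$. Put
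$$f(s)=\sum_ns^n\int e^{-\theta t}\,\mathsf f_n(dt),$$
and define $b,l,r,i,g$ similarly. By (3.3), $b=1/(1-f)$ and $g=i+lr/(1-f)$. By (3.8), the functions $f,l,r,i$ are analytic and uniformly bounded in a fixed disc of radius greater than $\sqrt d$.

Their coefficients are continuous at $(\varepsilon,\theta)=(0,0)$. Indeed, at $\varepsilon=0$, Lemma 1 implies that $x_{-1},\dots,x_n$ are infected during only finitely many bounded intervals. With probability tending to one, extra death marks of rate $\varepsilon$ miss these intervals and a chosen path to each. The same holds for the confined processes, and dominated convergence applies.

At $(0,0)$, Lemma 2 gives $f(\sqrt d)=1$. The coefficients of $f$ are nonnegative and $|\mathsf f_1|>0$. So this zero of $1-f$ is simple, and it is the only one in a slightly larger disc. By Hurwitz's theorem, nearby parameters also give exactly one zero in that disc. It is real, and we call it $1/\beta_{\varepsilon,\theta}$.

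Taking the residue gives (3.9), with $h_{\varepsilon,\theta}(D)=l(s)r(s)/(sf'(s))$ at $s=1/\beta_{\varepsilon,\theta}$. It also gives the expansion for $\mathsf b_n$. Lemma 2 identifies $\beta_{\varepsilon,0}$ with $\beta$. Discounting strictly decreases $f(s)$ for $s>0$, so $\beta_{\varepsilon,\theta}<\beta$ when $\theta>0$. $\square$

PROOF OF THEOREM 1. The assertions about occupation times are Lemma 1 and Proposition 1 at $\varepsilon=\theta=0$. For $u(n)$, use the same decomposition, replacing the occupation time of $x_n$ in $|\mathsf r_n|$ and $|\mathsf i_n^D|$ by the indicator that $x_n$ is ever infected. $\square$

**4. Proof of Theorem 2.** The plan is to show that both partial derivatives of $1/\chi$ have positive limits at $(0,0)$. By (2.2), this requires control of the intersection of a forward process with an independent dual process. We begin with the bound that keeps the intersection finite.

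At $\varepsilon=0$, for $|x-y|=n$, define
$$H_t(n)=\sum_z\int_0^t\tau_s(x,z)\tau_{t-s}(z,y)\,ds.$$
A hat on a measure with index $n$ will mean that it is taken at $\varepsilon=0$ and multiplied by $d^{n/2}$. We omit the superscript when $D=\{\mathcal O\}$.

Since $f(\sqrt d)=1$, the sum $\sum_n\hat{\mathsf f}_n$ is a probability measure on $(0,\infty)$. Its renewal measure is $U=\sum_n\hat{\mathsf b}_n$. Put
$$\mathsf m_l=\hat{\mathsf i}_l+\sum_{i+j=l}\hat{\mathsf l}_i*\hat{\mathsf r}_j,\qquad\mathsf m=\sum_l\mathsf m_l.$$
The measure $\mathsf m$ is finite by (3.8).

LEMMA 4. *For all $n$ and $t$,*
$$H_t(n)\le C(n+1)d^{-n/2}\,(\mathsf m*\mathsf m*U)([t,t+1])\le C(n+1)d^{-n/2}.\tag{4.1}$$

PROOF. An infected site stays infected for time $s$ with probability $e^{-s}$, so $H_t\le e\int_t^{t+1}H_s\,ds$. At most $2d^k$ sites lie at distance $k$ from the segment joining $x$ to $y$ and have a given projection on it. Therefore
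$$H_t(n)\le Cd^{-n/2}\sum_{i=0}^n\sum_{k\ge0}(\hat{\mathsf g}_{i+k}*\hat{\mathsf g}_{n-i+k})([t,t+1]).$$
By (3.3), $\hat{\mathsf g}_j\le\sum_{l\le j}\mathsf m_l*\hat{\mathsf b}_{j-l}$. For fixed $i,l,l'$, summing over the $k$ for which the indices are nonnegative,
$$\sum_k\hat{\mathsf b}_{i+k-l}*\hat{\mathsf b}_{n-i+k-l'}\le\sum_k\hat{\mathsf b}_{n+2k-l-l'}\le U.$$
This proves the first inequality. The second holds because a renewal measure gives bounded mass to unit intervals. $\square$

Let $\Lambda_R(z)$ be the ball of radius $R$ about $z$, and let $\Lambda_R=\Lambda_R(\mathcal O)$. With $A,B$ as in (2.2), define
$$X_t^R(x,y)=\sum_z\int_0^tP\big(z\in A\cap B,\ A\cap B\not\subset\Lambda_R(z)\big)\,ds.$$
On this event there are two paths from $(x,0)$ to $(y,t)$. At time $s$, one is at $z$ and the other is outside $\Lambda_R(z)$. They last separate before $s$ at an arrow out of some site $v$, and first meet after $s$ at an arrow into some site $v'$. By the BK inequality,
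$$X^R\le\tau\star Y^R\star\tau,\tag{4.2}$$
where $\star$ is convolution in space and time, and
$$Y_t^R(v,v')=\lambda^2\sum\ \sum_z\int_0^t\tau_s(v_1,z)\,\tau_{t-s}(z,v_1')\,p_R\,ds.$$
The first sum is over ordered pairs of neighbors $(v_1,v_2)$ containing $v$ and $(v_1',v_2')$ containing $v'$. The factor $p_R$ is the probability of a path from $(v_2,0)$ to $(v_2',t)$ which is outside $\Lambda_R(z)$ at time $s$. By monotonicity we may, and do, evaluate $Y^R$ at $\varepsilon=0$.

We have $p_R\le\tau_t(v_2,v_2')$, and $p_R\downarrow0$ as $R\to\infty$. For $|v-v'|=n$, Lemma 4 gives
$$Y_t^R(v,v')\le C(n+1)d^{-n/2}\sum_{|n'-n|\le2}\tau_t(n').\tag{4.3}$$
Since $\sum_n\sigma_n(n+1)d^{-n}<\infty$, Lemma 1 and dominated convergence give the weighted triangle condition
$$\rho_R:=\sum_vw(v)\int_0^\infty Y_t^R(\mathcal O,v)\,dt\to0\qquad\text{as }R\to\infty.\tag{4.4}$$

PROOF OF THEOREM 2. Limits in this proof are taken as $(\varepsilon,\theta)\to(0,0)$ with $\theta>0$. Put $\eta=1-\sqrt d\,\beta_{\varepsilon,\theta}>0$ and $h_0=h(\{\mathcal O\})$. By Proposition 1,
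$$\chi\sim(1-1/d)\,h_0\,\eta^{-2}.\tag{4.5}$$
Define a measure on subsets of the tree by
$$\nu=\sum_xw(x)\int_0^\infty e^{-\theta s}P(\zeta_s^x\in\cdot\,)\,ds.$$
It gives mass $\chi$ to the sets containing $\mathcal O$. Let $\pi_{\varepsilon,\theta}$ be its normalized restriction to these sets. For the rest of this proof, $A$ and $B$ are independent with law $\pi_{\varepsilon,\theta}$.

Write $1\{A\cap B\ne\varnothing\}=\sum_z1\{z\in A\cap B\}/|A\cap B|$. Then (2.2) and (2.7) give
$$-\partial_\varepsilon\chi=\chi^2P(A\cap B=\{\mathcal O\}),\qquad-\partial_\theta\chi=\chi^2E\big[|A\cap B|^{-1}\big].\tag{4.6}$$
All terms are nonnegative, so these identities hold in integrated form by Tonelli's theorem, which is all we need. In the same way, (4.2), (2.6) and (2.7) give
$$P(A\cap B\not\subset\Lambda_R)\le\rho_R.\tag{4.7}$$

Next we show that $\pi_{\varepsilon,\theta}$ converges. For nonempty $D\subset\Lambda_R$, duality gives
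$$\nu(A\cap D\ne\varnothing)=\sum_xw(x)\int_0^\infty e^{-\theta s}P(x\in\zeta_s^D)\,ds.$$
For $x\in S_R$, symmetry allows us to replace $x$ by $x_{|x|}$ inside the probability. By (2.5) and (3.9), the sites outside $S_R$ contribute $O(1/\eta)=o(\chi)$. Hence
$$\chi^{-1}\nu(A\cap D\ne\varnothing)\to h(D)/h_0.$$
By inclusion–exclusion, $\pi_{\varepsilon,\theta}$ converges weakly to a probability measure $\pi$.

By (4.4) and (4.7), $A\cap B$ is finite almost surely under $\pi\otimes\pi$, and the law of $|A\cap B|$ converges. Thus (4.6) yields
$$\begin{aligned}\partial_\varepsilon(1/\chi)&\to\kappa_1:=(\pi\otimes\pi)(A\cap B=\{\mathcal O\}),\\\partial_\theta(1/\chi)&\to\kappa_2:=E_{\pi\otimes\pi}\big[|A\cap B|^{-1}\big]>0.\end{aligned}\tag{4.8}$$

It remains to check that $\kappa_1>0$. By definition, $\nu$ is at least $e^{-\theta}$ times its image under one time unit of the process. Passing to the limit with the Feller property, we get the inequality of measures
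$$\pi(\cdot)\ge\int\pi(dA)\,P(\zeta_1^A\in\cdot\,,\ \mathcal O\in\zeta_1^A).\tag{4.9}$$
Sample $(A,B)$ from $\pi\otimes\pi$, and run the process from $A$. On the event that $\mathcal O$ has no death mark in $[0,1]$, (4.9) shows that $\zeta_1^A\cap B$ is almost surely finite. So for some $R$, with positive probability, this event occurs and $\zeta_1^A\cap B\subset\Lambda_R$.

Now delete all arrows into $\Lambda_R$ during $[0,1]$, and add a death mark at a uniform time in $[0,1]$ to each site of $\Lambda_R\setminus\{\mathcal O\}$. The modified marks have a law absolutely continuous with respect to the original one. On the event just described, they give $\zeta_1^A\cap B=\{\mathcal O\}$. By (4.9) again, $\kappa_1>0$.

Since $1/\chi(0,\theta)\to0$ as $\theta\downarrow0$, integration of (4.8) gives $1/\chi\sim\kappa_1\varepsilon+\kappa_2\theta$. By (4.5),
$$\eta^2\sim(1-1/d)\,h_0\,(\kappa_1\varepsilon+\kappa_2\theta).\tag{4.10}$$
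For fixed $\varepsilon$, $\beta_{\varepsilon,\theta}\to\beta$ as $\theta\downarrow0$, so (4.10) also holds along $\theta=0$. The birth rate $\lambda<\lambda^*$ of the theorem corresponds to $\varepsilon=(\lambda^*-\lambda)/\lambda$. This proves the first assertion, and (1.2) gives the second. $\square$

**5. Proof of Theorem 3.** In this section $\varepsilon=0$. We need the following case of the strong renewal theorem of Caravenna and Doney [4]. If a nonarithmetic probability measure on $(0,\infty)$ has tail asymptotic to $ct^{-1/2}$, then its renewal measure $V$ satisfies, for some $c'>0$,
$$V((t,t+s])\sim c's\,t^{-1/2}\qquad\text{as }t\to\infty,\text{ for every }s>0.\tag{5.1}$$
No local assumption on the step distribution is needed when the tail has this form.

We apply it to $U$ and to $U_2=\sum_n\hat{\mathsf b}_n*\hat{\mathsf b}_n$. The latter is the renewal measure obtained by cutting two independent processes at their common bridges and adding their elapsed times. By Proposition 1 and (4.10), the Laplace transforms of $U$ and $U_2$ are asymptotic to positive multiples of $1/\eta$, hence of $\theta^{-1/2}$. Karamata's theorem gives the required tails of the two step distributions. Both have densities. So $U$ and $U_2$ satisfy (5.1).

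Next we show that the pieces before the first cut and after the last do not disturb (5.1). Call a finite measure $\mathsf k$ on $[0,\infty)$ *tame* if
$$\mathsf k([t,t+1])=O(t^{-0.9}),\qquad\mathsf k([t,\infty))=O(t^{-0.4}).$$
Sums and convolutions of two tame measures are tame. Splitting at $t-r=\sqrt t$ shows that
$$\int_{[t/2,\,t+1]}(1+|t-r|)^{-1/2}\,\mathsf k(dr)=O(t^{-0.65}).\tag{5.2}$$
By dominated convergence on $[0,t/2]$, if $V$ satisfies (5.1), then so does $\mathsf k*V$, with constant $c'|\mathsf k|$.

By (2.2), $t\tau_t(n)\le H_t(n)$. By Proposition 1 and (4.10), for small $\theta>0$,
$$\int_0^\infty e^{-\theta t}H_t(n)\,dt\le C(n+1)\sum_kd^k\beta_{0,\theta}^{n+2k}\le C(n+1)d^{-n/2}\theta^{-1/2}.$$
Using Lemma 4, and summing over dyadic time intervals, we obtain for $t\ge1$
$$d^{n/2}\tau_t(n)\le\frac{C(n+1)}t,\qquad\hat{\mathsf g}_n([t,\infty))\le\frac{C(n+1)}{\sqrt t}.\tag{5.3}$$

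Each of $\hat{\mathsf i}_n^D$, $\hat{\mathsf l}_n^D$ and $\hat{\mathsf r}_n$ is at most $C\sum_{|n'-n|\le C}\hat{\mathsf g}_{n'}$ and has mass $O(e^{-cn})$. Use (5.3) for $n\le C\log t$, and the mass bound for larger $n$. This shows that their sums over $n$ are tame, and hence so is $\mathsf m$. Lemma 4 now improves to
$$H_t(n)\le C(n+1)d^{-n/2}(1+t)^{-1/2}.\tag{5.4}$$

LEMMA 5. *For finite nonempty $D,D'$, let*
$$W_t^{D,D'}=\sum_{n\ge0}d^n\int_0^tP(x_n\in\zeta_s^D)\,P(x_n\in\zeta_{t-s}^{D'})\,ds.$$
*Then $\sqrt t\,W_t^{D,D'}$ converges to a finite positive limit as $t\to\infty$.*

PROOF. By (5.3), each single term is $O(1/t)$. So we may shift indices and assume $D,D'\subset S_1^c$. Cut the two independent processes at their first and last common bridges in $\{1,\dots,n\}$, and sum over $n$. This gives
$$W_t^{D,D'}\,dt=\mathsf k_0+\mathsf k_1*U_2*\mathsf k_2.$$
Here $\mathsf k_0$ is the contribution with no common bridge, and $\mathsf k_1,\mathsf k_2\ne0$ are the initial and final pieces.

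In each $\mathsf k_i$, the part of spatial length $n$ has mass $O(e^{-cn})$. To see this, note that by (3.3) and (3.8), apart from an exponentially small term, the bridges of each process are weighted as an aperiodic renewal sequence whose delay, steps and terminal weight have exponential tails. Two independent such sequences have no common point in $[1,n/2]$ with exponentially small probability.

The part of length $n$ is also at most $C\sum\hat{\mathsf g}_{n'}*\hat{\mathsf g}_{n''}$, summed over $n',n''$ within bounded distance of $n$. As above, it follows that the $\mathsf k_i$ are tame. So the measure $W_t^{D,D'}dt$ satisfies (5.1). Since $W^{D,D'}_{t+s}\ge e^{-s}W^{D,D'}_t$, letting $s\downarrow0$ in (5.1) gives convergence of $\sqrt t$ times the density. $\square$

PROOF OF THEOREM 3. Let $A,B$ be as in (2.2), with $x=y=\mathcal O$. Then
$$t\tau_t(0)=\sum_z\int_0^tE\Big[\frac{1\{z\in A\cap B\}}{|A\cap B|}\Big]\,ds.$$
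Let $K_R(t)$ be the same expression with denominator $|A\cap B\cap\Lambda_R(z)|$. Clearly
$$0\le K_R(t)-t\tau_t(0)\le X_t^R(\mathcal O,\mathcal O).\tag{5.5}$$

There are $(1+1/d)d^n$ sites $z$ with $|z|=n\ge1$. For each, apply an automorphism sending $z$ to $\mathcal O$ and $\mathcal O$ to $x_n$. The random variable in $K_R$ then becomes a fixed linear combination of products
$$1\{A\cap D\ne\varnothing\}\,1\{B\cap D'\ne\varnothing\},\qquad D,D'\subset\Lambda_R.$$
By duality, $K_R(t)$ is a linear combination of the $W_t^{D,D'}$, up to $O(1/t)$. By Lemma 5, $\sqrt tK_R(t)$ converges for every $R$.

Kernels on the tree that depend only on distance commute under convolution. So (4.2) and (5.4) give
$$\begin{aligned}X_t^R(\mathcal O,\mathcal O)&\le\sum_v\int_0^tY_r^R(\mathcal O,v)\,H_{t-r}(|v|)\,dr\\&\le C\int_0^t(1+t-r)^{-1/2}\sum_vw(v)Y_r^R(\mathcal O,v)\,dr.\end{aligned}$$
In the second step we used $\sum_{|v|=n}(n+1)d^{-n/2}\le C\sigma_n$. The measure $\sum_vw(v)Y_r^R(\mathcal O,v)\,dr$ has mass $\rho_R$, and it is tame by (4.3) and (5.3). By (5.2),
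$$\limsup_{t\to\infty}\sqrt t\,X_t^R(\mathcal O,\mathcal O)\le C\rho_R.\tag{5.6}$$
Since $\rho_R\to0$, (5.5) and (5.6) show that $t^{3/2}\tau_t(0)$ converges to a finite limit.

Finally,
$$t\tau_t(0)\ge\frac{H_t(0)-X_t^R(\mathcal O,\mathcal O)}{|\Lambda_R|},\qquad H_t(0)\ge W_t^{\{\mathcal O\},\{\mathcal O\}}.$$
Lemma 5 and (5.6), with $R$ large and fixed, show that the limit is positive. $\square$
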